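\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd,times}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bdry}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\DeclareMathOperator{\OB}{OB}
\DeclareMathOperator{\Hom}{Hom}
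\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\title{Tight open books with negative monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least five, a product of negative symplectic Dehn twists can be the monodromy of a tight contact structure. More precisely, for $n\geq 2$ the open book with page $T^*S^n$ and monodromy $\tau^{-k}$ is tight whenever the underlying manifold is not a homotopy sphere. This answers two questions of Colin, Honda, and Tian about their obstruction to Liouville fillability. It also shows that, in every odd dimension above three, Legendrian surgery can turn a tight contact manifold into an overtwisted one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
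\tableofcontents

\section{Introduction}

Let $W$ be a Liouville domain of dimension $2n$, let $h$ be a symplectomorphism of $W$ supported in the interior, and let $\OB(W,h)$ be the closed contact $(2n+1)$-manifold with page $W$ and monodromy $h$. A contact manifold is {\em tight} if it is not overtwisted in the sense of \cite{BEM}.

Our aim is to show that, as soon as $n\geq2$, negativity of $h$ does not force $\OB(W,h)$ to be overtwisted.

\subsection{Negative Dehn twists and tightness}

For $n=1$, a monodromy which is not right-veering gives an overtwisted contact structure, by Honda-Kazez-Mati\'c~\cite{HKM}. Colin-Honda-Tian~\cite{CHT} used their contact class to define {\em strongly} and {\em weakly right-veering} symplectomorphisms for all $n$. They proved that if $h$ is not strongly right-veering, then $\OB(W,h)$ has no Liouville filling and satisfies the Weinstein conjecture \cite[Theorem 1.1.4]{CHT}. They also proved that a product of negative Dehn twists of a Weinstein domain is not weakly right-veering over $\R$ \cite[Theorem 8.1.6]{CHT}. They left open whether the conclusion can be strengthened:
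\be
\item[(Q1)] Is $\OB(W,h)$ overtwisted if $h$ is not strongly right-veering?
\item[(Q2)] Is this true at least when $h$ is a product of negative Dehn twists?
\ee

The basic examples are
$$M_{n,k}=\OB(T^*S^n,\tau^{-k}),\qquad k\geq1,$$
where $\tau$ is the positive Dehn twist along the zero section. The sphere $M_{n,1}$ is overtwisted by Casals-Murphy-Presas~\cite{CMP}. Contact homology is known to vanish for this and for many other negative monodromies \cite{BvK,CDvK,Zh}. Nevertheless, both questions have a negative answer for every $n\geq2$.

\begin{thm}\label{thm: main}
Let $n\geq2$ and $k\geq 2$. If $k$ is even or $n$ is odd, then $M_{n,k}$ is tight.
\end{thm}

By the Picard-Lefschetz formula, $H_n(M_{n,k})$ is $\Z/k$ for $n$ odd, $\Z$ for $n$ and $k$ even, and $0$ otherwise. The theorem therefore says that $M_{n,k}$ is tight whenever it is not a homotopy sphere. For odd $n\geq3$ it settles all cases: $M_{n,k}$ is overtwisted if and only if $k=1$.

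\begin{cor}\label{cor: main}
For every $n\geq2$, the tight contact manifold $M_{n,2}$ has the following properties:
\be
\item its monodromy is a product of negative Dehn twists, and is neither weakly nor strongly right-veering over $\R$;
\item a single Legendrian surgery makes it overtwisted; and
\item its contact homology, with untwisted $\Q$-coefficients, vanishes.
\ee
\end{cor}

By (2), Wand's theorem~\cite{Wa} that Legendrian surgery preserves tightness holds only in dimension three. Part (3) answers a question recorded in \cite[Section 1]{Zh}. The earlier tight examples with vanishing contact homology that we know of \cite{Av,ALZ} are $3$-dimensional. The proofs of the theorem and the corollary are completed in Section~\ref{section: proof}.

\subsection{Weak fillings in dimension five}

For $n=2$ we prove a stronger statement in Section~\ref{section: five}.

\begin{thm}\label{thm: five}
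Let $W$ be a $4$-dimensional Liouville domain and let $h=\tau_{S_1}^{\pm2}\cdots\tau_{S_m}^{\pm2}$, with arbitrary Lagrangian spheres $S_i$ and arbitrary signs. Then $\OB(W,h)$ is weakly fillable, and hence tight.
\end{thm}

Thus the Liouville fillings in \cite[Theorem 1.1.4]{CHT} cannot be replaced by weak ones. Theorem~\ref{thm: five} applies to the lift of any pure braid to a Milnor fiber of type $A$. This includes the Baldwin-Plamenevskaya braids
$$\sigma_1^{-\ell}\sigma_2\sigma_1^2\sigma_2=\sigma_1^{-\ell}(\sigma_2\sigma_1\sigma_2^{-1})^2\sigma_2^2$$
with $\ell$ even, for which tightness was left undecided in \cite[Section 1.2]{CHT}.

\subsection{The method in higher dimensions}

Theorem~\ref{thm: five} comes from Seidel's observation~\cite{Se1} that a squared Dehn twist in dimension four becomes isotopic to the identity after a deformation of the symplectic form. For $n\geq 3$ the manifolds $M_{n,k}$ have no weak filling (Remark~\ref{rmk: no filling}), so we replace both the filling and the deformation by algebraic counterparts.

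The filling is replaced by a functor into a Fukaya category whose twist acts like the monodromy. In Section~\ref{section: fillings} we show that such a functor survives positive stabilization and destabilization. On the other hand, it cannot exist for a negative stabilization. Tightness then follows from the Giroux correspondence of Breen-Honda-Huang~\cite{BHH}, on which the case $n\geq3$ depends. The strategy of detecting tightness by a stabilization-invariant property of open books is that of Wand~\cite{Wa}.

The deformation is replaced, in Section~\ref{section: derivation}, by a derivation $\delta$ of the wrapped Fukaya category over $\F_p$ which satisfies $\delta^p=0$. Here $p$ is a prime factor of $k$. We pass to $\delta$-equivariant objects and kill the induced ones, as in the hopfological algebra of Khovanov and Qi~\cite{Kh,Qi}. The twist $\tau^p$ then becomes invisible. The closest earlier results are those of Murphy-Siegel~\cite{MS} and Siegel~\cite{Si} on squared Dehn twists along even-dimensional spheres, with twisted or bulk-deformed coefficients. Lagrangians which are equivariant for an infinitesimal symmetry were introduced by Seidel-Solomon~\cite{SS}.

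Our methods do not decide the remaining case.

\begin{q}
Is the homotopy sphere $M_{n,k}$ tight when $n$ is even and $k\geq3$ is odd?
\end{q}

\section{Preliminaries}

\subsection{Open books and stabilizations}

We do not distinguish between a Liouville domain and its completion. An {\em isomorphism} of Liouville manifolds is an exact symplectomorphism which preserves the Liouville forms outside a compact set. Liouville homotopies give rise to isomorphisms \cite[Proposition 11.8]{CE}. Two open books are {\em equivalent} if an isomorphism of the pages conjugates the monodromies up to compactly supported symplectic isotopy.

A Lagrangian disk $c\subset W$ with Legendrian boundary is {\em regular} if $(W,c)$ is isomorphic to a pair obtained from the standard pair of balls $(B^{2n},B^n)$ by attaching Weinstein handles away from $\bdry B^n$. Disks which are regular in the sense of \cite{EGL}, and in particular cocores of critical handles, have this form \cite[Section 2]{EGL}. Regularity is preserved by isomorphisms and by attaching handles away from $\bdry c$.

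The {\em stabilization} of $(W,h)$ along a regular disk $c$ is $(W\cup H,\tau_S\circ h)$, where $H$ is an $n$-handle attached along $\bdry c$ and $S$ is the union of $c$ and the core of $H$. Stabilizations can be transported along equivalences.

A supporting open book is {\em strongly Weinstein} if, for some adapted contact form, all of its pages are Weinstein, with birth-death critical points allowed. The following is \cite[Section 1.1]{BHH}; the existence statement goes back to Giroux and Mohsen and is reproved in \cite{HH}.

\begin{thm}[Giroux correspondence]\label{thm: Giroux}
Every closed contact manifold is supported by a strongly Weinstein open book. Any two such open books are related by a sequence of stabilizations along regular disks, their inverses, conjugations, and Weinstein homotopies.
\end{thm}

The last two moves are equivalences in our sense.

\begin{lemma}\label{lemma: common}
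Two strongly Weinstein open books of the same contact manifold become equivalent after each is stabilized finitely many times.
\end{lemma}

\begin{proof}
Consider the stabilizations of $(W,h)$ along $c_1$ and $c_2$, with handles $H_1,H_2$ and twists $\tau_1,\tau_2$. A small perturbation makes $\bdry c_1$ and $\bdry c_2$ disjoint. The open book $(W\cup H_1\cup H_2,\tau_1h\tau_2)$ is a stabilization of $(W\cup H_2,h\tau_2)$, which is conjugate to $(W\cup H_2,\tau_2h)$. It is also conjugate to $(W\cup H_1\cup H_2,\tau_2\tau_1h)$, which is a stabilization of $(W\cup H_1,\tau_1h)$. Hence, up to equivalence, a destabilization followed by a stabilization can be replaced by a stabilization followed by a destabilization. Apply this repeatedly to the sequence given by Theorem~\ref{thm: Giroux}.
\end{proof}

\subsection{Wrapped Fukaya categories}\label{subsection: wrapped}

Let $n\geq3$ and let $\F$ be a field. Let $Y$ be a Weinstein manifold of dimension $2n$ with a trivialization of its canonical bundle, and let $\ff\subset\bdry Y$ be a closed Legendrian, possibly empty. We write $\cW(Y,\ff)$ for the $\Z$-graded partially wrapped Fukaya category over $\F$, closed under cones and summands. We use the following results of Ganatra-Pardon-Shende \cite[Section 1]{GPS}.
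\be
\item[(W1)] $\cW(Y,\ff)$ is generated by the cocores of the critical handles and the linking disks of $\ff$.
\item[(W2)] For a Legendrian $\Lambda$ disjoint from $\ff$, the category $\cW(Y,\ff)$ is the quotient of $\cW(Y,\ff\sqcup\Lambda)$ by the linking disks of $\Lambda$.
\item[(W3)] Let $Y'$ be obtained by attaching a handle along a sphere $\Lambda$ disjoint from $\ff$. If the handle is subcritical, then $\cW(Y',\ff)\simeq\cW(Y,\ff)$. If it is critical, then $\cW(Y',\ff)$ is the homotopy pushout of
$$\cW(T^*B^n)\longleftarrow\cW(T^*S^{n-1})\longrightarrow\cW(Y,\ff\sqcup\Lambda).$$
All the functors come from inclusions of Liouville sectors. The cotangent fiber of $S^{n-1}$ goes to the linking disk of $\Lambda$, and from there to the cocore.
\ee
Here $\cW(T^*B^n)\simeq\cW(B^{2n},\bdry B^n)\simeq\Perf\F$, and $\cW(T^*S^{n-1})\simeq\Perf\F[y]$ with $|y|=2-n$ by Abouzaid~\cite{Ab}. In both cases the cotangent fiber is the free module of rank one.

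For graded Lagrangian spheres $S$ and $L$ we also use two facts from \cite[Section 12 and Corollary 17.17]{Se2}.
\be
\item[(W4)] $HF^*(S,S)\cong H^*(S^n;\F)$, and the product $HF^*(L,S)\otimes HF^{n-*}(S,L)\to HF^n(S,S)$ is a perfect pairing.
\item[(W5)] $\tau_S(L)$ is isomorphic to the cone of the evaluation map $\Hom(S,L)\otimes S\to L$.
\ee
Compactly supported symplectomorphisms always carry the grading which is trivial at infinity.

\section{Weak fillings in dimension five}\label{section: five}

In this section we prove Theorem~\ref{thm: five}. Let $\beta$ be the Liouville form of $W$.

\subsection{Deforming the monodromy}

The next lemma is Seidel's argument \cite[Section 1]{Se1}, applied to several spheres at once.

\begin{lemma}\label{lemma: fragile}
There are a closed $2$-form $\eta$ and a smooth family of diffeomorphisms $h_s$, for $|s|$ small, all supported in a fixed compact subset of the interior of $W$, such that:
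\be
\item $h_0=h$, and $h_s$ preserves $\omega_s=d\beta+s\eta$; and
\item for $s\neq0$, $h_s$ is generated by a compactly supported time-dependent Hamiltonian with respect to $\omega_s$.
\ee
\end{lemma}

\begin{proof}
Since $S_i\cdot S_i=-2$, a generic linear combination $\eta$ of Thom forms of the $S_i$ has nonzero integral over every $S_i$. With $\eta$ fixed, it suffices to treat one factor $\tau_S^{\pm2}$.

Identify a neighborhood of $S$ with a neighborhood of the zero section of $\pi:T^*S^2\to S^2$. There $\eta$ is cohomologous to $c\,\pi^*\nu$, where $\nu$ is the round area form and $c\neq0$. By Moser's argument, changing $\eta$ by the differential of a compactly supported $1$-form changes $\omega_s$ by a smooth family of diffeomorphisms starting at the identity. We may therefore assume that $\eta=c\,\pi^*\nu$ near $S$.

The action of $SO(3)$ near $S$ is then Hamiltonian for $\omega_s$, and its moment map has norm $\mu_s=(|\xi|^2+c^2s^2)^{1/2}$ at a covector $\xi$. Where $\mu_s\neq 0$, the flow of $\mu_s$ is the rotation about the axis of the moment map, so it is $2\pi$-periodic. Fix a small $\varepsilon>0$ and a function $\varrho$ with $\varrho'=1$ on $[0,\varepsilon]$ and $\varrho=0$ on $[2\varepsilon,\infty)$. The time-$2\pi$ flow of $\varrho(\mu_s)$ is the identity where $0<\mu_s<\varepsilon$. It therefore defines a family of symplectomorphisms which is smooth in $s$, including at $s=0$. At $s=0$ this map and its inverse are the squares of the model Dehn twist and of its inverse. For $s\neq0$ the Hamiltonian $\varrho(\mu_s)$ is smooth, which gives (2).
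\end{proof}

\subsection{The filling}

A compact symplectic $6$-manifold $(Z,\Omega)$ is a {\em weak filling} of $(\bdry Z,\ker\alpha)$ if
\begin{equation}\label{eqn: weak}
\alpha\wedge\big((1-u)\,d\alpha+u\,\Omega|_{\bdry Z}\big)^2>0\quad\mbox{for all } u\in[0,1],
\end{equation}
with respect to the boundary orientation. Overtwisted manifolds have no semipositive weak fillings, by \cite{MNW} and \cite[Section 10]{BEM}, and semipositivity is automatic in dimension six.

\begin{proof}[Proof of Theorem~\ref{thm: five}]
The form $\omega_s$ descends to the mapping torus of $h_s$, which we fiber over $\R/2\pi\Z$ with coordinate $\phi$. Identify these mapping tori with the mapping torus $N$ of $h$ by a smooth family of bundle isomorphisms which are the identity near the boundary. We obtain a smooth family of closed $2$-forms $\varpi_s$ on $N$, equal to $d\beta$ near $\bdry N$.

Since $H^1_c(T^*S^2;\R)=0$, we have $h^*\beta=\beta+df$ with $f$ compactly supported. Hence $\varpi_0=d\lambda$, where $\lambda=\beta+d(\chi(\phi)f)$ and $\chi$ is a cutoff function going from $0$ to $1$. Fix $s\neq0$ so small that all the forms $(1-u)\varpi_0+u\varpi_s$, $u\in[0,1]$, are symplectic on the fibers. By compactness, for all large $\kappa$ the form $\alpha=\lambda+\kappa\,d\phi$ satisfies
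\begin{equation}\label{eqn: on N}
\alpha\wedge\big((1-u)\,d\alpha+u\,\varpi_s\big)^2>0\quad\mbox{on $N$, for all } u\in[0,1].
\end{equation}

By Lemma~\ref{lemma: fragile}(2) there is a bundle isomorphism $N\cong W\times S^1$, equal to the identity near the boundary, which takes $\varpi_s$ to $\omega_s+dH\wedge d\phi$. Here $H:W\times S^1\to\R$ vanishes near the boundary. We take $\kappa>\max|H|$.

Let $\widehat W=W\cup([0,\infty)_\sigma\times\bdry W)$ and extend $H$ by zero. Choose a smooth proper function $\zeta$ on $\widehat W$ which vanishes on $W$ and is a function of $\sigma$ with positive derivative for $\sigma>0$. Set
$$Z=\{(x,re^{i\phi})\in\widehat W\times\C\ :\ \tfrac12r^2\leq\kappa+H(x,\phi)-\zeta(x)\},\qquad\Omega=\omega_s+r\,dr\wedge d\phi.$$
The part of $\bdry Z$ over $W$ is a copy of $N$ on which $\Omega$ restricts to $\varpi_s$. Over the cylindrical end, $\Omega$ has the primitive $e^\sigma\beta|_{\bdry W}+\frac12r^2d\phi$, whose Liouville vector field points out of $Z$. This primitive restricts to a contact form which extends $\alpha$ over $\bdry W\times D^2$ as the standard neighborhood of the binding. Thus $(\bdry Z,\ker\alpha)=\OB(W,h)$. Condition \eqref{eqn: weak} holds over the end because $\Omega|_{\bdry Z}=d\alpha$ there, and it holds on $N$ by \eqref{eqn: on N}.
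\end{proof}

\section{A consequence of overtwistedness}

From now on $n\geq3$. In this section we show that an overtwisted disk in $M_{n,k}$ would force a finite list of relations among Lagrangian spheres.

\subsection{A configuration of spheres}

\begin{prop}\label{prop: configuration}
Suppose $M_{n,k}$ is overtwisted. Then there are a Weinstein domain $X$ of dimension $2n$ and Lagrangian spheres $S_0,\dots,S_r$, $U_0,\dots,U_s$, $A_0,\dots,A_s$ in $X$ with the properties below. We write
$$A_j'=\tau_{S_0}^{-k}(A_j),\qquad(L_0,\dots,L_m)=(S_0,\dots,S_r,A_0',\dots,A_s').$$
\be
\item[(X1)] There is a chain $B^{2n}=X_{-1}\subset X_0\subset\dots\subset X_m=X$, where $X_i$ is obtained by attaching an $n$-handle along the boundary of a regular disk $c_i\subset X_{i-1}$, and $\bdry c_i$ misses the earlier cocores. The sphere $L_i$ is the union of $c_i$ and the core of this handle.
\item[(X2)] The cocore $E_j$ of the handle belonging to $A_j'$ misses all the $S_i$ and $U_i$, and meets $A_j$ transversely in one point.
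\item[(X3)] $U_j$ meets $A_j$ transversely in one point.
\item[(X4)] The sphere $\tau_{U_{j+1}}^{-1}\cdots\tau_{U_s}^{-1}\,\tau_{S_r}\cdots\tau_{S_1}(A_j')$ is isotopic, as a graded Lagrangian, to $\tau_{U_j}(A_j)$ if $j\geq1$, and to $\tau_{U_0}^{-1}(A_0)$ if $j=0$.
\ee
\end{prop}

By (X1), $X$ is $2$-connected, so gradings make sense.

\begin{proof}
We first check that $(T^*S^n,\tau^{-k})$ is strongly Weinstein for every $k$. Take a model twist which is the lift of the antipodal map near the zero section. Then $\tau^{-k}$ changes the canonical $1$-form by $d\varrho$, where $\varrho$ is a function of the length of a covector and is constant near the zero section. Adding a multiple of $d\varrho$ to the Liouville form does not change the derivative of the length along the Liouville vector field. Near the zero section, use the usual Weinstein perturbation by a height function on $S^n$, and join this function to its pullback through height functions. This joins the Liouville form to its pullback through Weinstein forms, as required.

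The manifold $M_{n,1}$ is an overtwisted $S^{2n+1}$ \cite{CMP}, and connected sum with it permutes the homotopy classes of almost contact structures on $M_{n,k}$. By the existence and uniqueness theorems of \cite{BEM}, the overtwisted manifold $M_{n,k}$ is therefore contactomorphic to $M'\# M_{n,1}$ for some contact manifold $M'$. Let $(V,f)$ be a strongly Weinstein open book for $M'$. The boundary connected sum $(V\natural T^*S^n,\tau_{U_0}^{-1}f)$, with $U_0$ the zero section, is a second strongly Weinstein open book for $M_{n,k}$.

By Lemma~\ref{lemma: common} the two open books have a common stabilization. On its page $W'$ there is a compactly supported symplectic isotopy
\begin{equation}\label{eqn: relation}
\tau_{S_r}\cdots\tau_{S_1}\,\tau_{S_0}^{-k}\ \simeq\ \tau_{U_s}\cdots\tau_{U_1}\,\tau_{U_0}^{-1}f.
\end{equation}
Here $S_0$ is the zero section of the first page, and $S_i,U_j$, for $i,j\geq1$, are the spheres created by the two sequences of stabilizations. Legendrian spheres in general position are disjoint, so in both sequences we may assume that each attaching sphere misses the earlier cocores.

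Let $a_0$ be a cotangent fiber of $U_0$, and for $j\geq1$ let $a_j$ be the cocore of the handle which creates $U_j$. These are disjoint regular disks in $W'$. The disk $a_j$ meets $U_j$ transversely once, and misses the supports of $f$ and of $\tau_{U_i}$ for $i<j$.

Now give $W'$ the handle decomposition coming from the first sequence, and put the $\bdry a_j$ in general position. Let $X$ be obtained from $W'$ by attaching $n$-handles along $\bdry a_0,\dots,\bdry a_s$, and let $A_j$ be the union of $a_j$ and the corresponding core. Then $A'_j$ is the union of the same core and the regular disk $\tau_{S_0}^{-k}(a_j)$. Since $T^*S^n$ is obtained from $B^{2n}$ by attaching a handle along $\bdry B^n$, (X1) holds. Properties (X2) and (X3) hold by construction, and (X4) follows by applying \eqref{eqn: relation} to $A_j$.
\end{proof}

\section{Categorical fillings}\label{section: fillings}

This section is purely algebraic. Let $K$ be an $E_\infty$-algebra over a field. A {\em category} is a small, idempotent-complete, $K$-linear stable $\infty$-category \cite{Lu} whose $\Hom$'s are perfect $K$-modules. Functors are exact and $K$-linear, and tensor products and duals are over $K$. A $K$-module is {\em free of rank one} if it is a shift of $K$. We fix a category $\cE$.

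\subsection{Spherical objects}

An object $S\in\cE$ is {\em spherical} if $Q_S=\Cone(K\to\End S)$ is isomorphic to $K[-n]$ and, for all $L\in\cE$, composition induces an isomorphism
\begin{equation}\label{eqn: spherical}
\Hom(L,S)\stackrel\sim\longrightarrow\Hom(S,L)^\vee\otimes Q_S.
\end{equation}
The twist and the dual twist are
$$T_SL=\Cone\big(\Hom(S,L)\otimes S\to L\big),\qquad T^-_SL=\Fib\big(L\to\Hom(L,S)^\vee\otimes S\big).$$
Put $V=\Hom(S,L)$ and apply $\Hom(-,S)$ to the triangle $T_SL[-1]\to V\otimes S\to L$. By the octahedral axiom, \eqref{eqn: spherical} says that the composition
\begin{equation}\label{eqn: spherical 2}
V^\vee\to V^\vee\otimes\End S\to\Hom(T_SL[-1],S)
\end{equation}
is an isomorphism. In other words, $T_SL\to V\otimes S[1]$ is a coevaluation map, and so $T_S^-T_SL\cong L$.

\subsection{Definition of a filling}

Let $F:\cA\to\cE$ be a functor with a right adjoint $G$. Its {\em twist} $T_F$ is defined by the counit triangle
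$$FGL\longrightarrow L\stackrel{\eta_L}\longrightarrow T_FL.$$

\begin{defn}
$F$ is a {\em filling} if, for all $L\in\cE$ and $Y\in\cA$, the composition
$$\rho_{L,Y}:\Hom(GL,Y)\stackrel F\longrightarrow\Hom(FGL,FY)\longrightarrow\Hom(T_FL[-1],FY)$$
is an isomorphism.
\end{defn}

This is one of the axioms of a spherical functor \cite{AL}. The model is the functor which sends the thimbles of a Lefschetz fibration to their vanishing cycles \cite{Se2}. The next two lemmas are versions of the known factorization and gluing results for spherical twists \cite{HLS,Ba}; we prove the forms we need.

\begin{lemma}\label{lemma: factor}
Let $F:\cA\to\cE$ have a right adjoint $G$. Let $\Delta\in\cA$ satisfy $\End\Delta=K$, and suppose $S=F\Delta$ is spherical. Put $\cA'=\{Y:\Hom(Y,\Delta)=0\}$ and assume that
\begin{equation}\label{eqn: star}
F:\Hom(\Delta,Y)\to\Hom(S,FY)\ \mbox{ is an isomorphism for all } Y\in\cA'.
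\end{equation}
Then $F'=F|_{\cA'}$ has a right adjoint, $T_FL\cong T_ST_{F'}L$ for all $L$, and $F$ is a filling if and only if $F'$ is.
\end{lemma}

\begin{proof}
For $Y\in\cA$, the fiber of $Y\to\Hom(Y,\Delta)^\vee\otimes\Delta$ lies in $\cA'$. This defines a right adjoint to the inclusion of $\cA'$, and shows that $\cA'$ and $\Delta$ generate $\cA$. So $F'$ has a right adjoint $G'$, which sits in a triangle
$$G'L\to GL\to V\otimes\Delta,\qquad V=\Hom(GL,\Delta)^\vee.$$
The counit of $F'$ is the composition $FG'L\to FGL\to L$. Taking the fibers of the two counits gives a map of triangles
\begin{equation}\label{eqn: triangles}
\begin{CD}
T_{F'}L[-1]@>>>T_FL[-1]@>>>V\otimes S\\
@VVV@VVV@|\\
FG'L@>>>FGL@>>>V\otimes S.
\end{CD}
\end{equation}
The connecting map $V\otimes S\to T_{F'}L$ of the top row is adjoint to the right vertical arrow in
$$\begin{CD}
\Hom(\Delta,G'L)@>>>\Hom(\Delta,GL)@>>>V\\
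@VVV@VVV@VVV\\
\Hom(S,FG'L)@>>>\Hom(S,L)@>>>\Hom(S,T_{F'}L).
\end{CD}$$
The left arrow is an isomorphism by \eqref{eqn: star}, and the middle one by adjunction. Hence the right one is an isomorphism too, and $T_FL\cong T_ST_{F'}L$.

For $Y\in\cA$, Diagram \eqref{eqn: triangles} gives a map of triangles
$$\begin{CD}
\Hom(V\otimes\Delta,Y)@>>>\Hom(GL,Y)@>>>\Hom(G'L,Y)\\
@VVV@VV{\rho_{L,Y}}V@VVV\\
\Hom(V\otimes S,FY)@>>>\Hom(T_FL[-1],FY)@>>>\Hom(T_{F'}L[-1],FY).
\end{CD}$$
If $Y\in\cA'$, then the left arrow is an isomorphism by \eqref{eqn: star} and the right arrow is the map $\rho$ for $F'$. If $Y=\Delta$, then $\rho_{L,Y}$ is the isomorphism \eqref{eqn: spherical 2} for the object $T_{F'}L$. The last assertion follows.
\end{proof}

\subsection{Stabilization and destabilization}

\begin{lemma}\label{lemma: stabilize}
Given spherical objects $S_1,\dots,S_r$, there is a filling $F$ with $T_FL\cong T_{S_r}\cdots T_{S_1}L$ for all $L$, whose image lies in the subcategory generated by the $S_i$.
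\end{lemma}

\begin{proof}
For $r=0$ take $\cA=0$. Suppose $F':\cA'\to\cE$, with right adjoint $G'$, has been constructed for $S_1,\dots,S_{r-1}$, and put $S=S_r$. Let $\cA$ be the category of triples $(V,Y,\varphi)$ with $V\in\Perf K$, $Y\in\cA'$, and $\varphi:V\otimes S\to F'Y$. Set $F(V,Y,\varphi)=\Cone\varphi$. A right adjoint is
$$GL=\big(\Hom(S,T_{F'}L[-1]),\,G'L,\,\varphi_L\big),$$
where $\varphi_L$ is the evaluation followed by $T_{F'}L[-1]\to F'G'L$. Indeed, the morphisms from the generators $(0,Y,0)$ and $(K,0,0)$ to $GL$ are $\Hom(F'Y,L)$ and $\Hom(S[1],L)$.

The object $\Delta=(K[-1],0,0)$ satisfies $\End\Delta=K$ and $F\Delta=S$. The objects with no morphisms to $\Delta$ are the triples $(0,Y,0)$, and $F$ identifies $\Hom(\Delta,(0,Y,0))$ with $\Hom(S,F'Y)$. Now apply Lemma~\ref{lemma: factor}.
\end{proof}

\begin{lemma}\label{lemma: destabilize}
Let $F:\cA\to\cE$ be a filling and let $\epsilon:\cE\to\Perf K$ be a functor with $\epsilon F=0$. Let $U\stackrel v\to A\stackrel w\to Z$ be an exact triangle such that:
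\be
\item $U$ and $A$ are spherical, $\epsilon U=0$, and $\epsilon A$ is free of rank one;
\item $\Hom(U,A)$ is free on $v$ and $\Hom(A,Z)$ is free on $w$; and
\item $T_FA\cong Z$.
\ee
Then some restriction $F'$ of $F$ is a filling with $T_{F'}L\cong T_U^-T_FL$ for all $L$.
\end{lemma}

\begin{proof}
Under the isomorphism (3), $\eta_A=aw$ for some $a\in H^0(K)$. Both $\epsilon(\eta_A)$ and $\epsilon(w)$ are isomorphisms, because $\epsilon$ kills their fibers. Hence $a$ is a unit, and the counit $FGA\to A$ is isomorphic to $v$.

Put $\Delta=GA$, so that $F\Delta\cong U$. Adjunction identifies $\End\Delta$ with $\Hom(U,A)$ and sends the identity to $v$. Hence $\End\Delta=K$.

Suppose $\Hom(Y,\Delta)=0$. By adjunction $\Hom(FY,A)=0$, and since $A$ is spherical, $\Hom(A,FY)=0$. Therefore the second of the two maps composing $\rho_{A,Y}$ is an isomorphism. As $F$ is a filling, the first one is an isomorphism as well, and this is \eqref{eqn: star}. Lemma~\ref{lemma: factor} now gives a filling $F'$ with $T_FL\cong T_UT_{F'}L$. Apply $T_U^-$.
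\end{proof}

\section{A derivation of the wrapped Fukaya category}\label{section: derivation}

Let $X$ and $L_0,\dots,L_m$ satisfy (X1), and let $C_i$ be the cocore of the $i$th handle. Then $C_i$ misses $L_l$ for $l<i$ and meets $L_i$ transversely once. Let $p$ be a prime and $\F=\F_p$. {\em We assume that $p=2$ or that $n$ is odd.} Operators of degree $n-1$ then produce no Koszul signs.

\subsection{A presentation of $\cW(X)$}

By (X1), all the handles can be attached at the same time, along a Legendrian link $\Lambda_0\sqcup\dots\sqcup\Lambda_m\subset\bdry B^{2n}$. Let $D^\circ$ be a dg model for the endomorphism algebra of the sum of the linking disks in $\cW(B^{2n},\sqcup_i\Lambda_i)$, with idempotents $e_0,\dots,e_m$. Let $y_i\in e_iD^\circ e_i$ be a cocycle representing the image of $y$.

The map $\F[y]\to\F$ has the cofibrant replacement $\F[y]\to\F\langle y,z\rangle$ with $dz=y$. Hence (W1) and (W3) show that $\cW(X)\simeq\Perf D$, where
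$$D=D^\circ\langle z_0,\dots,z_m\rangle,\qquad z_i=e_iz_ie_i,\quad|z_i|=1-n,\quad dz_i=y_i,$$
and the $z_i$ are adjoined freely. We order products so that a Lagrangian $L$ is a left $D$-module with $e_iL\simeq\Hom(C_i,L)$. We choose a semi-free model for each such module.

Let $X^{(i)}$ be the result of attaching all the handles except the $i$th, and let $D_i\subset D$ be generated by $D^\circ$ and the $z_l$ with $l\neq i$. By (W3) again, $D_i\subset D$ is a model for the functor $\cW(X^{(i)},\Lambda_i)\to\cW(X)$.

\begin{lemma}\label{lemma: exceptional}
$\Ext^*_{D_i}(L_i,L_i)=\F$, concentrated in degree $0$.
\end{lemma}

\begin{proof}
The domain $X^{(i)}$ is obtained from $X_{i-1}$ by attaching handles away from $\Lambda_i=\bdry c_i$, so $c_i$ is regular in $X^{(i)}$. Choose a handle decomposition of $(X^{(i)},c_i)$ which starts from $(B^{2n},B^n)$, with the critical handles attached last and at the same time. By (W2) and (W3), the quotient of $\cW(X^{(i)},\Lambda_i)$ by the cocores of these handles is $\cW(B^{2n},\bdry B^n)\simeq\Perf\F$, and the linking disk goes to $\F$.

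These cocores miss $c_i$, and so they miss $L_i$ when viewed in $X$. The $D_i$-module $L_i$ therefore vanishes on them, and is pulled back from a module over the quotient. The latter is one-dimensional, since $HF^*(C_i,L_i)$ is. Pullback of modules along a quotient functor is fully faithful, which proves the lemma.
\end{proof}

\subsection{The derivation and its obstruction classes}

Let $\delta_i$ be the derivation of $D$ of degree $n-1$ which vanishes on $D_i$ and sends $z_i$ to $e_i$. For a linear combination $\delta$ of the $\delta_i$, both $[d,\delta]$ and $\delta^p$ are derivations which vanish on $D^\circ$ and on all the $z_i$. Hence
$$[d,\delta]=0,\qquad\delta^p=0.$$

A {\em $\delta$-connection} on a semi-free $D$-module $L$ is an $\F$-linear map $\nabla$ of degree $n-1$ with $\nabla(a\ell)=\delta(a)\ell+a\nabla\ell$. One exists: let $\nabla$ vanish on a basis. The commutator $[d,\nabla]$ is closed and $D$-linear. Its class
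$$o_\delta(L)\in\Ext^n_D(L,L)$$
is independent of $\nabla$ and linear in $\delta$, and it vanishes if and only if some $\delta$-connection commutes with $d$.

\begin{lemma}\label{lemma: delta}
There is a linear combination $\delta$ of the $\delta_i$ such that $o_\delta(L_0)\neq0$ and $o_\delta(L_l)=0$ for all $l\geq1$.
\end{lemma}

\begin{proof}
For a semi-free $D$-module $L$ there is an exact sequence of complexes
$$0\to\End_D(L)\to\End_{D_i}(L)\xrightarrow{\ [\,\cdot\,,z_i]\ }\End_\F(e_iL)[1-n]\to0.$$
The last map is onto because $z_i$ is adjoined freely: given $\varphi\in\End_\F(e_iL)$, define a preimage to be zero on a basis of $L$, and extend it to words by the Leibniz rule, replacing one $z_i$ at a time by $\varphi$. A $\delta_i$-connection is the same thing as a preimage of the identity. Hence $o_{\delta_i}(L)$ is the image of the identity of $e_iL$ under the connecting homomorphism. The middle complex computes $\Ext_{D_i}^*(L,L)$, since $D$ is semi-free as a left $D_i$-module.

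If $l<i$, then $e_iL_l$ is acyclic, so $o_{\delta_i}(L_l)=0$. If $l=i$, then the identity of $e_iL_i$ is nonzero in cohomology, while $\Ext_{D_i}^{n-1}(L_i,L_i)=0$ by Lemma~\ref{lemma: exceptional}. So $o_{\delta_i}(L_i)\neq0$. Each $\Ext^n_D(L_l,L_l)$ is one-dimensional, so the classes $o_{\delta_i}(L_l)$ form an invertible triangular matrix.
\end{proof}

We fix such a $\delta$.

\subsection{Equivariant objects}

Let $\Gamma=\bigoplus_{j\geq0}\theta^jD$ be the dg algebra obtained by adjoining a closed element $\theta$ of degree $n-1$ with $\theta a-a\theta=\delta(a)$. Since $\delta^p=0$, the element $\psi=\theta^p$ is central. Its degree is
$$q=p(n-1)>n.$$
Put $\overline\Gamma=\Gamma/(\psi)$. The {\em reduction} of a dg $\overline\Gamma$-module is its underlying $D$-module. A {\em lift} of a $D$-module $L$ is a dg $\overline\Gamma$-module whose reduction is quasi-isomorphic to $L$.

\begin{lemma}\label{lemma: lift}
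A Lagrangian sphere $L$ with $o_\delta(L)=0$ has a lift.
\end{lemma}

\begin{proof}
We use the higher homotopies of Shamash and Eisenbud \cite[Section 7]{Ei}. A connection $\nabla$ which commutes with $d$ makes $L$ a dg $\Gamma$-module. The exact triangle
$$\RHom_\Gamma(L,L)\to\RHom_D(L,L)\xrightarrow{[\nabla,\,\cdot\,]}\RHom_D(L,L)[n-1]$$
and (W4) show that $\Ext^j_\Gamma(L,L)=0$ for $j>n$.

Let $J$ be a semi-free resolution of $L$ over $\Gamma$. We solve successively for $\Gamma$-linear endomorphisms $\sigma_i$ of $J$, of degree $1+i(q-2)$, such that
$$[d,\sigma_1]=\psi,\qquad[d,\sigma_i]=-\textstyle\sum_{0<a<i}\sigma_a\sigma_{i-a}\quad(i\geq2).$$
Each right-hand side is closed, by the previous equations and the centrality of $\psi$. It has degree $2+i(q-2)\geq q>n$, so it is exact and a solution exists.

Put $\overline J=J/\psi J$ and let $t$ be a formal variable of degree $2-q$. Consider
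$$\widehat L=\textstyle\bigoplus_{j\geq0}\overline J\,t^{-j},\quad\mbox{with differential } d+\textstyle\sum_{i\geq1}\sigma_it^i,$$
where terms with a positive power of $t$ are discarded. The square of the differential is $t\psi=0$, so $\widehat L$ is a dg $\overline\Gamma$-module.

We claim that $J\to\overline Jt^0\subset\widehat L$ is a quasi-isomorphism. The map $\psi$ is injective on $J$, and $d\sigma_1x=\psi x$ for every cocycle $x\in J$. The long exact sequence of $0\to J\to J\to\overline J\to0$ therefore gives
$$H(\overline J)=H(J)\oplus\sigma_1H(J),$$
with $\sigma_1$ injective on the first summand. Also $\sigma_1^2=-[d,\sigma_2]$ vanishes on $H(\overline J)$. The filtration of $\widehat L$ by $j$ is exhaustive and bounded below. The first page of its spectral sequence is $\bigoplus_jH(\overline J)t^{-j}$ with differential $\sigma_1t$, so the second page is $H(J)t^0$. This proves the claim.
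\end{proof}

\subsection{The localized category}\label{subsection: Tate}

Let $\fH=\F[\theta]/(\theta^p)$, a cocommutative Hopf algebra with $\theta$ primitive. Let $\cV$ be the derived category of dg $\fH$-modules with finite-dimensional cohomology. It is symmetric monoidal under $\otimes_\F$.

Since $|\theta|\geq2$, truncation by degree shows that the trivial module $\F$ generates $\cV$, and that a module with one-dimensional cohomology is a shift of $\F$. Hence there is a symmetric monoidal equivalence $\cV\simeq\Perf R$, where $R=\RHom_\fH(\F,\F)$ is an $E_\infty$-algebra \cite[Section 7.1.2]{Lu}. The periodic resolution of $\F$ shows that $H^*(R)$ is a free module over a polynomial ring $\F[t]$, with $|t|=2-q<0$, on two generators of degrees $0$ and $2-n$. In particular,
\begin{equation}\label{eqn: R}
H^j(R)=0\ \mbox{ for } j>0,\qquad\mbox{and}\qquad K:=R[t^{-1}]\neq0.
\end{equation}

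Let $\cF\subset\Perf D$ be the subcategory generated by the Lagrangian spheres. By (W4) each sphere is spherical in $\cF$, and by (W5) the twists $T_S$ and $T_S^-$ act on spheres as $\tau_S$ and $\tau_S^{-1}$.

Let $\cC$ be the derived category of those dg $\overline\Gamma$-modules whose reductions lie in $\cF$. The category $\cV$ acts on $\cC$ by the tensor product over $\F$, with $\theta$ acting on both factors. The morphism object $\Hom_\cC(L,L')\in\cV$ is the complex $\RHom_D(L,L')$, on which $\theta$ acts by the commutator. Thus $\cC$ is a category over $R$ in the sense of Section~\ref{section: fillings}. The cohomology of the $R$-module $\Hom_\cC(L,L')$ is $\Ext^*_{\overline\Gamma}(L,L')$.

Forgetting $\theta$ commutes with cones, tensor products, duals, and morphism objects, and it detects isomorphisms. This has the following consequences.
\be
\item[(R1)] An object of $\cV$ is zero, or free of rank one over $R$, if its underlying complex is acyclic, or has one-dimensional cohomology, respectively. In the second case a homogeneous element is a generator if its reduction is nonzero.
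\item[(R2)] Every lift of a Lagrangian sphere is spherical in $\cC$, and its twist and dual twist commute with reduction.
\ee

Finally, let $\cC_K=\cC\otimes_{\Perf R}\Perf K$. It is generated by the objects of $\cC$, and their morphism modules are obtained by inverting $t$. The functor $\cC\to\cC_K$ preserves spherical objects and commutes with their twists and dual twists.

\subsection{The $p$th power of the twist}

The sphere $S=L_0$ has $o_\delta(S)\neq0$. The next proposition is where this is used.

\begin{prop}\label{prop: power}
If $\widehat L\in\cC$ is a lift of $L$, then $T_S^pL$ has a lift which is isomorphic to $\widehat L$ in $\cC_K$.
\end{prop}

\begin{proof}
Let $P=\overline\Gamma\otimes_DS=\bigoplus_{0\leq j<p}\theta^jS$ be the induced module. Its reduction is filtered by the $D$-submodules $P_j=\bigoplus_{i<j}\theta^iS$, and each $P_{j+1}/P_j$ is a shift of $S$. So $P\in\cC$. The space $\Ext^*_{\overline\Gamma}(P,P)=\Ext^*_D(S,P)$ is finite-dimensional, so it is killed by a power of $t$. Hence $P\cong0$ in $\cC_K$.

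Put $V=\RHom_{\overline\Gamma}(P,\widehat L)=\RHom_D(S,L)$, viewed as a complex over $\F$. The cone of the evaluation map $V\otimes_\F P\to\widehat L$ is isomorphic to $\widehat L$ in $\cC_K$. We show that its reduction is $T_S^pL$. The rest of the proof takes place in $\cF$.

Let $\nabla$ be a $\delta$-connection on $S$ and let $0<j<p$. Modulo lower powers of $\theta$ we have $a\theta^j=\theta^ja-j\theta^{j-1}\delta(a)$. It follows that $x\mapsto\theta^jx-j\theta^{j-1}\nabla x$ is a $D$-linear splitting, ignoring differentials, of $P_{j+1}/P_{j-1}\to P_{j+1}/P_j$. The connecting map
\begin{equation}\label{eqn: connecting}
P_{j+1}/P_j\to(P_j/P_{j-1})[1]
\end{equation}
is therefore $\pm j\,o_\delta(S)$, which generates $\Ext_D^n(S,S)$.

Let $Z_j=\Cone(V\otimes P_j\to L)$, so that $Z_0=L$. There are exact triangles
$$V\otimes(P_{j+1}/P_j)\stackrel{f_j}\longrightarrow Z_j\longrightarrow Z_{j+1}\stackrel{b_j}\longrightarrow V\otimes(P_{j+1}/P_j)[1].$$
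We claim that each $f_j$, $0\leq j<p$, is an evaluation map, that is, it identifies a shift of $V$ with $\Hom(S,Z_j)$. This is clear for $j=0$. Assume it for $j-1$, and apply $\Hom(S,-)$ to the triangle containing $f_{j-1}$. We find that $b_{j-1}$, followed by the projection $\End S\to Q_S$, identifies $\Hom(S,Z_j)$ with a shift of $V\otimes\Ext^n_D(S,S)$. Up to sign, $b_{j-1}f_j$ is the identity of $V$ tensored with \eqref{eqn: connecting}. This proves the claim for $j$.

Hence $Z_{j+1}\cong T_SZ_j$ for $0\leq j<p$, and $Z_p\cong T_S^pL$.
\end{proof}

\section{Proof of tightness}\label{section: proof}

\subsection{Proof of Theorem~\ref{thm: main}}

The case $n=2$ is contained in Theorem~\ref{thm: five}. Let $n\geq3$. By hypothesis $k$ has a prime factor $p$ such that $p=2$ or $n$ is odd. Suppose that $M_{n,k}$ is overtwisted, take $X$ and the spheres given by Proposition~\ref{prop: configuration}, and apply Section~\ref{section: derivation}.

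\medskip\noindent
{\em Step 1.} By Lemmas~\ref{lemma: delta} and \ref{lemma: lift}, the spheres $S_1,\dots,S_r$ and $A'_0,\dots,A'_s$ have lifts $\widehat S_i$ and $\widehat A'_j$. We have $A_j=\tau_{S_0}^k(A'_j)$. Applying Proposition~\ref{prop: power} $k/p$ times, we get lifts $\widehat A_j$ of $A_j$ with
\begin{equation}\label{eqn: invisible}
\widehat A_j\cong\widehat A_j'\quad\mbox{in }\cC_K.
\end{equation}

The idempotent of the cocore $E_j$ commutes with $\theta$. Multiplication by it defines a functor $\epsilon_j:\cC\to\cV\simeq\Perf R$, whose reduction is $\Hom(E_j,-)$. We use the same name for the induced functor $\cC_K\to\Perf K$. By (X2) and (R1), $\epsilon_j$ kills every lift of a shift of an $S_i$ or a $U_i$, and $\epsilon_j\widehat A_j$ is free of rank one.

\medskip\noindent
{\em Step 2.} By (X3), for a suitable grading of $U_j$ there is a triangle $U_j\to A_j\to T_{U_j}A_j$ in $\cF$, whose first map spans $\Ext^*_D(U_j,A_j)$. By (W4), composition with this map sends $\Ext_D^*(A_j,U_j)$ isomorphically onto $\Ext_D^n(A_j,A_j)$. Hence $\Ext^*_D(A_j,T_{U_j}A_j)$ is one-dimensional, spanned by the second map.

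Dually, for a suitable grading of $U_0$ there is a triangle $T^-_{U_0}A_0\to A_0\to U_0$, in which each of the two maps spans a one-dimensional space $\Ext^*_D$.

\medskip\noindent
{\em Step 3.} For $j=s,s-1,\dots,0$ we construct lifts $\widehat U_{j+1},\dots,\widehat U_s$ of $U_{j+1},\dots,U_s$, and a filling $F_j$ with target $\cC_K$, such that $\epsilon_iF_j=0$ for all $i$ and
\begin{equation}\label{eqn: induction}
T_{F_j}L\cong\Phi_jL\ \mbox{ for all } L\in\cC_K,\quad\mbox{where }\ \Phi_j=T^-_{\widehat U_{j+1}}\cdots T^-_{\widehat U_s}\,T_{\widehat S_r}\cdots T_{\widehat S_1}.
\end{equation}
For $j=s$ this is Lemma~\ref{lemma: stabilize}.

Suppose the construction has been made for $j$, and put $Z_j=\Phi_j\widehat A_j'\in\cC$. By (X4) and (R2), $Z_j$ is a lift of $T_{U_j}A_j$ if $j\geq1$, and of $T_{U_0}^-A_0$ if $j=0$. By \eqref{eqn: invisible} and \eqref{eqn: induction},
\begin{equation}\label{eqn: Z}
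Z_j\cong T_{F_j}\widehat A_j\quad\mbox{in }\cC_K.
\end{equation}

Let $j\geq1$. By Step 2 and (R1), $\Hom_\cC(\widehat A_j,Z_j)$ is free on a morphism $w$ of degree $0$. Define $\widehat U_j$ by the triangle
$$\widehat U_j\stackrel v\longrightarrow\widehat A_j\stackrel w\longrightarrow Z_j.$$
Its reduction is isomorphic to the triangle of Step 2. So $\widehat U_j$ is a lift of $U_j$, and $\Hom_\cC(\widehat U_j,\widehat A_j)$ is free on $v$. By Step 1, (R2), and \eqref{eqn: Z}, the image of this triangle in $\cC_K$ satisfies the hypotheses of Lemma~\ref{lemma: destabilize} with $\epsilon=\epsilon_j$. That lemma provides $F_{j-1}$ as a restriction of $F_j$.

\medskip\noindent
{\em Step 4.} It remains to derive a contradiction from $F_0$. By Step 2 and (R1) there is a triangle
$$Z_0\stackrel w\longrightarrow\widehat A_0\stackrel v\longrightarrow\widehat U_0$$
in $\cC$, where $\widehat U_0$ is a lift of $U_0$ and $\Hom_\cC(\widehat A_0,\widehat U_0)$ is free on $v$. Since $\epsilon_0\widehat U_0=0$, the map $\epsilon_0(w)$ is an isomorphism.

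The object $\widehat A_0$ is spherical and $H^{n+1}(R)=0$. Hence $\End_\cC(\widehat A_0)$ is free over $R$ on the identity and an element $\omega$ of degree $n$. The element $\omega$ induces endomorphisms of degree $n$ of the modules $\epsilon_0\widehat A_0$ and $\Hom_\cC(\widehat A_0,\widehat U_0)$, which are free of rank one. Since $H^n(R)=0$,
$$\epsilon_0(\omega)=0,\qquad v\omega=0.$$

Now pass to $\cC_K$. By \eqref{eqn: Z}, the filling $F_0$ provides a morphism $\eta:\widehat A_0\to Z_0$ whose fiber is in the image of $F_0$. So $\epsilon_0(\eta)$ is an isomorphism. Write $w\eta=a+b\,\omega$ with $a,b\in H^*(K)$. Applying $\epsilon_0$ shows that $a$ is a unit. On the other hand,
$$0=vw\eta=a\,v,$$
so $a=0$. Hence $K=0$, which contradicts \eqref{eqn: R}. Therefore $M_{n,k}$ is tight. \qed

\subsection{Proof of Corollary~\ref{cor: main}}

Part (1) is \cite[Theorem 8.1.6]{CHT}. Legendrian surgery along the zero section in a page composes the monodromy with $\tau$ (see \cite{vK}). It therefore turns $M_{n,2}$ into $M_{n,1}$, which is overtwisted \cite{CMP}. This proves (2). The surgery cobordism induces a unital algebra map from the contact homology of $M_{n,1}$ to that of $M_{n,2}$ \cite{Pa}. The former vanishes \cite{BvK}, which proves (3). \qed

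\begin{rmk}\label{rmk: no filling}
For $n\geq3$ we have $H^2(M_{n,k};\R)=0$, so a weak filling of $M_{n,k}$ could be deformed to a strong one \cite{MNW}. Attaching $k-1$ Weinstein handles would then fill the overtwisted sphere $M_{n,1}$, which is impossible \cite{SSZ}. Thus, in contrast with dimension five, these tight manifolds have no weak filling.
\end{rmk}

\begin{thebibliography}{CDvK}

\bibitem[Ab]{Ab} M.\ Abouzaid, {\em A cotangent fibre generates the Fukaya category}, Adv.\ Math.\ {\bf 228} (2011).

\bibitem[AL]{AL} R.\ Anno and T.\ Logvinenko, {\em Spherical DG-functors}, J.\ Eur.\ Math.\ Soc.\ {\bf 19} (2017).

\bibitem[Av]{Av} R.\ Avdek, {\em Combinatorial Reeb dynamics on punctured contact 3-manifolds}, Geom.\ Topol.\ {\bf 27} (2023).

\bibitem[ALZ]{ALZ} R.\ Avdek, Y.\ Li, and Z.\ Zhou, {\em Algebraic overtwistedness of contact $(+1)$-surgeries via augmented Floer theories}, arXiv:2610.19333.

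\bibitem[Ba]{Ba} F.\ Barbacovi, {\em On the composition of two spherical twists}, preprint (2020).

\bibitem[BEM]{BEM} M.\ S.\ Borman, Y.\ Eliashberg, and E.\ Murphy, {\em Existence and classification of overtwisted contact structures in all dimensions}, Acta Math.\ {\bf 215} (2015).

\bibitem[BvK]{BvK} F.\ Bourgeois and O.\ van Koert, {\em Contact homology of left-handed stabilizations and plumbing of open books}, Commun.\ Contemp.\ Math.\ {\bf 12} (2010).

\bibitem[BHH]{BHH} J.\ Breen, K.\ Honda, and Y.\ Huang, {\em The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[CMP]{CMP} R.\ Casals, E.\ Murphy, and F.\ Presas, {\em Geometric criteria for overtwistedness}, J.\ Amer.\ Math.\ Soc.\ {\bf 32} (2019).

\bibitem[CDvK]{CDvK} R.\ Chiang, F.\ Ding, and O.\ van Koert, {\em Non-fillable invariant contact structures on principal circle bundles and left-handed twists}, arXiv:1312.3526.

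\bibitem[CE]{CE} K.\ Cieliebak and Y.\ Eliashberg, {\em From Stein to Weinstein and back}, Amer.\ Math.\ Soc.\ Colloq.\ Publ.\ {\bf 59}, 2012.

\bibitem[CHT]{CHT} V.\ Colin, K.\ Honda, and Y.\ Tian, {\em Applications of higher-dimensional Heegaard Floer homology to contact topology}, arXiv:2006.05701.

\bibitem[Ei]{Ei} D.\ Eisenbud, {\em Homological algebra on a complete intersection, with an application to group representations}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 260} (1980).

\bibitem[EGL]{EGL} Y.\ Eliashberg, S.\ Ganatra, and O.\ Lazarev, {\em Flexible Lagrangians}, Int.\ Math.\ Res.\ Not.\ (2020); arXiv:1510.01287.

\bibitem[GPS]{GPS} S.\ Ganatra, J.\ Pardon, and V.\ Shende, {\em Sectorial descent for wrapped Fukaya categories}, J.\ Amer.\ Math.\ Soc.\ {\bf 37} (2024).

\bibitem[HLS]{HLS} D.\ Halpern-Leistner and I.\ Shipman, {\em Autoequivalences of derived categories via geometric invariant theory}, Adv.\ Math.\ {\bf 303} (2016).

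\bibitem[HH]{HH} K.\ Honda and Y.\ Huang, {\em Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem[HKM]{HKM} K.\ Honda, W.\ Kazez, and G.\ Mati\'c, {\em Right-veering diffeomorphisms of compact surfaces with boundary}, Invent.\ Math.\ {\bf 169} (2007).

\bibitem[Kh]{Kh} M.\ Khovanov, {\em Hopfological algebra and categorification at a root of unity: the first steps}, J.\ Knot Theory Ramifications {\bf 25} (2016).

\bibitem[Lu]{Lu} J.\ Lurie, {\em Higher algebra}, 2017.

\bibitem[MNW]{MNW} P.\ Massot, K.\ Niederkr\"uger, and C.\ Wendl, {\em Weak and strong fillability of higher dimensional contact manifolds}, Invent.\ Math.\ {\bf 192} (2013).

\bibitem[MS]{MS} E.\ Murphy and K.\ Siegel, {\em Subflexible symplectic manifolds}, Geom.\ Topol.\ {\bf 22} (2018).

\bibitem[Pa]{Pa} J.\ Pardon, {\em Contact homology and virtual fundamental cycles}, J.\ Amer.\ Math.\ Soc.\ {\bf 32} (2019).

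\bibitem[Qi]{Qi} Y.\ Qi, {\em Hopfological algebra}, Compos.\ Math.\ {\bf 150} (2014).

\bibitem[SSZ]{SSZ} W.\ Schmaltz, S.\ Suhr, and K.\ Zehmisch, {\em Non-fillability of overtwisted contact manifolds via polyfolds}, preprint (2020).

\bibitem[Se1]{Se1} P.\ Seidel, {\em Lectures on four-dimensional Dehn twists}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math.\ {\bf 1938}, Springer, 2008.

\bibitem[Se2]{Se2} P.\ Seidel, {\em Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[SS]{SS} P.\ Seidel and J.\ Solomon, {\em Symplectic cohomology and $q$-intersection numbers}, Geom.\ Funct.\ Anal.\ {\bf 22} (2012).

\bibitem[Si]{Si} K.\ Siegel, {\em Squared Dehn twists and deformed symplectic invariants}, arXiv:1609.08545.

\bibitem[vK]{vK} O.\ van Koert, {\em Lecture notes on stabilization of contact open books}, M\"unster J.\ Math.\ {\bf 10} (2017).

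\bibitem[Wa]{Wa} A.\ Wand, {\em Tightness is preserved by Legendrian surgery}, Ann.\ of Math.\ {\bf 182} (2015).

\bibitem[Zh]{Zh} Z.\ Zhou, {\em Contact $(+1)$-surgeries and algebraic overtwistedness}, arXiv:2307.12635.

\end{thebibliography}

\end{document}
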